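# The Maximal-Error Capacity Region of the Multiple Access Channel Is Uncomputable, With or Without Conferencing Encoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The capacity region of the two-user discrete memoryless multiple access channel under the maximal error criterion has been unknown since 1978, when Dueck showed that it can differ from the average-error region. We prove that it is uncomputable: no algorithm determines the sum capacity to within any fixed number of bits. This holds for deterministic channels, for channels with strictly positive rational transition probabilities, and for encoders which conference at any fixed finite rates. It is also undecidable whether the two error criteria give the same sum capacity. The conferencing capacity needed to reach the full-cooperation sum rate, which has a single-letter formula under average error, cannot be approximated under maximal error. The proof converts a system of matrix equations into a channel. Exact solutions give perfect codes, and every nearly optimal code yields an approximate solution. The undecidability theorem of Bowen, Chapman and Vidick then applies.

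## I. Introduction

### A. Motivation

Two base stations serving one terminal form a multiple access channel (MAC). A backbone link lets them cooperate, and a designer wants to know how large this link must be for the two stations to perform like a single transmitter. Wiese, Boche, Bjelaković and Jungnickel [1] answered this question with a single-letter formula, even in the presence of channel uncertainty.

Their answer concerns the error probability averaged over all message pairs. This is a guarantee about independent, uniformly distributed messages. It allows some message pairs to be lost every time they are sent, and it gives no protection if the two data streams are dependent in an unknown way. A guarantee for arbitrary data requires a small *maximal* error probability. It is observed in [1] that the random codes used there meet this requirement, and that the average criterion is needed only when a deterministic code is extracted.

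One would therefore like a coding theorem for deterministic codes under maximal error, and a formula for the cooperation they need. We show that neither exists in computable form, even if the channel is known exactly.

### B. Theory

The average-error capacity region of the MAC is due to Ahlswede [2] and Liao [3]. Willems [4] extended it to conferencing encoders, and [1] treats compound channels with partial state information.

Dueck [5] found a deterministic MAC whose maximal-error region is strictly smaller than its average-error region. The difference disappears if an encoder may randomize (Cai [6]). It also disappears if a helper who knows both messages can talk to the encoders at any positive rate (Noorzad, Effros and Langberg [7]). For ordinary deterministic encoders the region has remained unknown; see the discussion in [8]. Even for the binary adder channel, the first upper bounds below the average-error sum capacity are very recent [9], [10].

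Negative algorithmic results are known for other models. Capacity can be uncomputable for channels with memory [11] and for compound channels with infinitely many states [12]. Solvability of general coding networks [13] and membership in the closed entropy cone [14] are undecidable. Closest to our setting, Leditzky, Alhejji, Levin and Smith [15] built MACs from nonlocal games and obtained undecidability for senders who share entanglement. A hardness result for an entanglement-assisted zero-error problem appears in [16]. The channels in the present paper are classical, finite and memoryless. They have two senders and one receiver, and there is no assistance of any kind.

Our source of undecidability is the theorem of Bowen, Chapman and Vidick [17], a strengthening of $\mathrm{MIP}^*=\mathrm{RE}$ [18]. The contribution here is the reduction to channel coding. It rests on a channel made of switches which the two senders operate jointly. A nearly optimal maximal-error code must keep a certain bilinear form almost constant on pairs of codewords. We prove that this forces both codebooks to be described approximately by signed permutation matrices satisfying prescribed equations.

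Code pairs with a constant inner product were studied by Ahlswede, El Gamal and Pang [19]. The use of the Friedgut–Kalai–Naor theorem [20] to recognize coordinate functions is borrowed from dictatorship testing. Packing several integer equations into one by positional weights is the familiar device from knapsack reductions.

### C. Organization of the Paper

Section II contains the model, the main results and the definition of the channel. The codes are constructed in Section III, and the converses are proved in Section IV. Section V gives applications and a small example, and Section VI concludes. The Appendix states the results quoted from the literature and translates [17] into matrix equations.

### D. Notation

Logarithms are to base 2, $h$ is the binary entropy function, and $d_H$ is Hamming distance. For integers $a\le b$ we write $[a,b]=\{a,\dots,b\}$.

A *signed permutation matrix* has exactly one nonzero entry in each row and column, and this entry is $\pm1$. For a real $n\times n$ matrix $D$ we set $\|D\|^2=\frac1n\sum_{i,i'}D_{ii'}^2$. For functions on a cube $\{\pm1\}^\Omega$, the inner product $\langle\cdot,\cdot\rangle$, the norm $\|\cdot\|_2$ and probabilities refer to the uniform distribution.

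## II. Channel Model and Main Results

### A. The Channel Model

A MAC is a stochastic matrix $W(z|x,y)$ with finite alphabets $\mathcal X,\mathcal Y,\mathcal Z$, used without memory.

**Definition 1.** A code$(n,M_1,M_2,C_1,C_2)$ consists of a Willems conference, two encoders and a decoder.

The senders hold messages $j\in[1,M_1]$ and $k\in[1,M_2]$. They exchange symbols in finitely many rounds, each symbol being a function of its sender's message and of the symbols received earlier. The product of the alphabet sizes used by sender $\nu$ is at most $2^{nC_\nu}$.

If $\xi=\xi(j,k)$ is the transcript, the codewords are $f_1(j,\xi)\in\mathcal X^n$ and $f_2(k,\xi)\in\mathcal Y^n$. The decoder is a map $\Phi:\mathcal Z^n\to[1,M_1]\times[1,M_2]$. The *maximal error* is
$$\max_{j,k}\;W^n\bigl(\{\mathbf z:\Phi(\mathbf z)\ne(j,k)\}\,\big|\,f_1(j,\xi),f_2(k,\xi)\bigr).$$

**Definition 2.** A pair $(R_1,R_2)$ is *achievable* if for all $\varepsilon,\lambda>0$ and all large $n$ there is such a code with maximal error at most $\lambda$ and $\frac1n\log M_\nu\ge R_\nu-\varepsilon$ for $\nu=1,2$. The achievable pairs form the capacity region. The supremum of $R_1+R_2$ over this region is denoted by $C_{\max}(W,C_1,C_2)$.

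Without cooperation we write $C_{\max}(W)=C_{\max}(W,0,0)$. The average-error sum capacity and the full-cooperation sum capacity are
$$C_{\rm av}(W)=\max_{p(x)p(y)}I(X,Y;Z),\qquad C^\infty(W)=\max_{p(x,y)}I(X,Y;Z).$$
One has $C_{\max}(W)\le C_{\rm av}(W)\le C^\infty(W)\le\log|\mathcal Z|$.

A *deterministic* MAC is a function $\phi:\mathcal X\times\mathcal Y\to\mathcal Z$, and $\phi^n$ denotes its letterwise extension. Sets $\mathcal A_1\subset\mathcal X^n$, $\mathcal A_2\subset\mathcal Y^n$ form a *uniquely decodable pair* if $\phi^n$ is injective on $\mathcal A_1\times\mathcal A_2$. Cartesian powers of such a pair are again uniquely decodable, so its rates are achievable.

### B. The MAC Without Cooperation

**Theorem 1.** *There is an algorithm which, given a Turing machine $\mathsf M$ and a positive integer $\Delta$, outputs a deterministic MAC $\phi:\mathcal X\times\mathcal Y\to\mathcal Z$, with $\log|\mathcal Z|$ an integer, such that the following hold.*

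1. *$C_{\rm av}(\phi)=C^\infty(\phi)=\log|\mathcal Z|$.*
2. *If $\mathsf M$ halts, then for some blocklength $d$ there is a uniquely decodable pair with $|\mathcal A_1|=|\mathcal A_2|=|\mathcal Z|^{d/2}$. Hence $C_{\max}(\phi)=\log|\mathcal Z|$.*
3. *If $\mathsf M$ does not halt, then every uniquely decodable pair of every blocklength $n$ satisfies*
$$\frac1n\log|\mathcal A_1||\mathcal A_2|\le\log|\mathcal Z|-\Delta .$$
*Hence $C_{\max}(\phi)\le\log|\mathcal Z|-\Delta$.*

*Remark 1.*

1. It is thus undecidable whether a given deterministic MAC satisfies $C_{\max}=C_{\rm av}$.
2. On a deterministic MAC, any maximal error below 1 means zero error. Part 3 is therefore a strong converse.
3. The alphabets depend on $\mathsf M$ and $\Delta$. The theorem rules out a general solution, but not solutions for particular channels.

### C. The MAC with Conferencing Encoders

The second theorem shows that the dichotomy survives both conferencing and noise. For the channel $\phi$ of Theorem 1 and $0\le\eta\le1/48$, let
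$$W_\eta(z|x,y)=(1-\eta)\,1_{\{z=\phi(x,y)\}}+\frac{\eta}{|\mathcal Z|}.$$

**Theorem 2.** *For all $C_1,C_2\ge0$,*
$$\begin{aligned}C_{\max}(W_\eta,C_1,C_2)&\ge(1-h(24\eta))\log|\mathcal Z|&&\text{if }\mathsf M\text{ halts},\\ C_{\max}(W_\eta,C_1,C_2)&\le\log|\mathcal Z|-\Delta+C_1+C_2&&\text{otherwise.}\end{aligned}$$

The cooperation needed for the full-cooperation sum rate is
$$\Gamma(W)=\inf\{C_1+C_2:\ C_{\max}(W,C_1,C_2)=C^\infty(W)\}.$$
It is finite, because one sender can pass its entire message to the other. Its average-error counterpart is the subject of [1, Corollary 1].

**Corollary 1.** *Fix a positive integer $\kappa$ and finite $C_1,C_2\ge0$.*

1. *No algorithm computes $C_{\max}(W,C_1,C_2)$ to within $\kappa$ for all deterministic MACs $W$. The same holds for the class of MACs with strictly positive rational entries. In particular, the capacity region cannot be approximated to within any fixed Hausdorff distance.*
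2. *No algorithm distinguishes deterministic MACs with $\Gamma=0$ from those with $\Gamma\ge\kappa$. This holds even among channels which need no cooperation under average error.*

*Proof.* 1) Fix an integer $\Delta>2\kappa+C_1+C_2+1$. Given $\mathsf M$, compute $\phi$. Take $\eta=0$ for the deterministic class. For the positive class, compute a rational $\eta\in(0,1/48]$ with $h(24\eta)\log|\mathcal Z|\le1$. By Theorem 2, a $\kappa$-approximation of $C_{\max}(W_\eta,C_1,C_2)$ is at least $\log|\mathcal Z|-1-\kappa$ exactly if $\mathsf M$ halts. This would decide the halting problem.

2) Take $\Delta=\kappa$. If $\mathsf M$ halts, then $\Gamma(\phi)=0$ by Theorem 1. Otherwise $\Gamma(\phi)\ge\kappa$ by Theorem 2 with $\eta=0$. In both cases $C_{\rm av}(\phi)=C^\infty(\phi)$. ∎

*Remark 2.* A MAC is a compound MAC with one state. Corollary 1 therefore also applies to the compound MACs of [1] with Willems conferencing.

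### D. The Switch Channel

We first describe the algebraic problem which the channel will encode.

**Definition 3.** A *system* is a list of integer matrices $c^1,\dots,c^J$ indexed by $[0,G]\times[0,G]$, where $G\ge1$. A *$\delta$-solution of dimension $n$* is a family of $n\times n$ signed permutation matrices $S_{\mu g}$, for $\mu\in\{1,2\}$ and $g\in[0,G]$, such that $S_{10}=S_{20}=I$ and the matrices
$$D_j=\sum_{g,g'}c^j_{gg'}\,S_{1g}^TS_{2g'}\tag{1}$$
satisfy $\|D_j\|\le\delta$ for all $j$.

**Lemma 1.** *From $\mathsf M$ one can compute a system and a rational $\delta>0$ with the following properties. If $\mathsf M$ halts, the system has a $0$-solution. Otherwise it has no $\delta$-solution of any dimension.*

This is deduced from [17] in the Appendix.

Fix a system. We combine its equations into one bilinear form. Set
$$m=1+\max_j\sum_{g,g'}|c^j_{gg'}|,\qquad s_{gg'}=\sum_{j=1}^Jm^{j-1}c^j_{gg'},\qquad\sigma=\sum_{g,g'}|s_{gg'}|.$$
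Let $\mathcal G=\{1,2\}\times[0,G]$ and $\mathcal G^+=\{1,2\}\times[1,G]$.

**Lemma 2.** *One can compute integers $w_\alpha\ge3\sigma+1$, $\alpha\in\mathcal G^+$, with the following property. If $\mu\in\{1,2\}$ and nonnegative integers $N_\alpha$ satisfy*
$$\sum_{\alpha\in\mathcal G^+}N_\alpha w_\alpha=\sum_{g=1}^Gw_{\mu g},$$
*then $N_\alpha=1$ for $\alpha\in\{\mu\}\times[1,G]$ and $N_\alpha=0$ otherwise.*

*Proof.* Number the elements of $\mathcal G^+$ by $t(\alpha)\in[0,2G-1]$. Put $w=3\sigma+(G+1)^{2G}$ and $w_\alpha=w+(G+1)^{t(\alpha)}$. The right side of the equation is less than $(G+1)w$, so $\sum_\alpha N_\alpha\le G$. Hence $\sum_\alpha N_\alpha(G+1)^{t(\alpha)}<w$. Now reduce the equation modulo $w$ and compare digits in base $G+1$. ∎

A *control letter* is a vector $x\in\{\pm1\}^{\mathcal G}$, and its *header* is $\pi(x)=(x_{10},x_{20})$. For two control letters define
$$\beta(x,y)=\sum_{(\mu,g)\in\mathcal G^+}w_{\mu g}\,(x_{\mu g}y_{\mu g}-x_{\mu0}y_{\mu0})+\sum_{g,g'=0}^Gs_{gg'}\,(x_{1g}y_{2g'}-x_{2g'}y_{1g}).\tag{2}$$
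Let $K=2\sum_\alpha w_\alpha+2\sigma$ be the sum of the absolute values of the coefficients. For a positive integer $L$, put $\Lambda=LK$ and write
$$L\beta(x,y)=\sum_{l=1}^{\Lambda}\chi_l(x,y),\tag{3}$$
where each $\chi_l$ is a signed monomial $\pm x_\alpha y_{\alpha'}$.

**Definition 4.** The *switch channel* $\phi_L$ has input alphabet $\{\pm1\}^{\mathcal G}\times\{\pm1\}^\Lambda$ for each sender and output alphabet $\{\pm1\}^{4+\Lambda}$. It is given by
$$\phi_L\bigl((x,p),(y,p')\bigr)=(\pi(x),\pi(y),z_1,\dots,z_\Lambda),\qquad z_l=\begin{cases}p_l&\text{if }\chi_l(x,y)=1,\\ p'_l&\text{if }\chi_l(x,y)=-1.\end{cases}$$

Thus the receiver sees both headers and $\Lambda$ data lanes. Each lane is switched to one of the senders by a product of two control bits. The channel of Theorem 1 is a power $\phi=\phi_L^t$, with $L$ and $t$ chosen in Section IV-C.

At blocklength $n$, we write a control word as $\mathbf x=(\mathbf x_\alpha)_{\alpha\in\mathcal G}$ with $\mathbf x_\alpha\in\{\pm1\}^n$. Its header $\pi(\mathbf x)$ lies in $\{\pm1\}^\Omega$, where $\Omega=\{1,2\}\times[1,n]$. We denote by $\beta(\mathbf x,\mathbf y)$ the sum of (2) over the $n$ letters. A *slot* is a pair $(l,i)$ of a lane and a time. By (3), the numbers of slots switched to sender 1 and to sender 2 are, respectively,
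$$\tfrac12\bigl(\Lambda n+L\beta(\mathbf x,\mathbf y)\bigr)\qquad\text{and}\qquad\tfrac12\bigl(\Lambda n-L\beta(\mathbf x,\mathbf y)\bigr).\tag{4}$$

## III. The Achievability Proofs

Everything in this section holds for arbitrary $L$ and $t$.

### A. The Deterministic Channel

If the two inputs of $\phi_L$ are independent and uniform, then the pair of headers is uniform. Given the control letters, the lane outputs are uniform as well. So the whole output is uniform, which proves part 1 of Theorem 1.

**Lemma 3.** *If the system has a $0$-solution of dimension $n$, then $\phi_L$ has a uniquely decodable pair of blocklength $n$ with $\log|\mathcal A_1|=\log|\mathcal A_2|=n(2+\Lambda/2)$.*

*Proof.* Sender 1 uses $2n$ message bits as its header $\mathbf u=(\mathbf u_1,\mathbf u_2)\in\{\pm1\}^\Omega$ and sets $\mathbf x_{\mu g}=S_{\mu g}\mathbf u_\mu$. Sender 2 forms $\mathbf y$ from its header $\mathbf v$ in the same way.

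The first sum in (2) contributes nothing to $\beta(\mathbf x,\mathbf y)$, because the $S_{\mu g}$ are orthogonal. The second sum contributes $\mathbf u_1^TD\mathbf v_2-\mathbf v_1^TD\mathbf u_2$, where $D=\sum_jm^{j-1}D_j=0$. Hence $\beta(\mathbf x,\mathbf y)=0$ for all $\mathbf u,\mathbf v$.

The switch in a given slot now has the form $\pm u_rv_{r'}$. The sign and the indices $r,r'\in\Omega$ depend only on the slot. By (3), these signed monomials add up to the zero function. Distinct monomials $u_rv_{r'}$ are linearly independent, so each occurs equally often with both signs. We can therefore partition the slots, once and for all, into $\Lambda n/2$ pairs whose two switches are opposite for every $\mathbf u,\mathbf v$.

Each sender assigns one further message bit to each pair and puts it into both slots. One slot then delivers the bit of sender 1, and the other delivers the bit of sender 2. The receiver sees $\mathbf u$ and $\mathbf v$, so it knows which is which. ∎

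If $\mathsf M$ halts, there is a $0$-solution of some dimension $d$. Direct sums give $0$-solutions in all dimensions divisible by $d$. Lemma 3 in dimension $td$ proves part 2 of Theorem 1.

### B. The Noisy Channel

We prove the first bound of Theorem 2 without using the conference. The dimension $d$ may be enormous, so the loss caused by the noise must not depend on it.

Let $n$ be a multiple of $d$, and use the code of Lemma 3 in dimension $N=tn$. It carries $k=\frac n2\log|\mathcal Z|=N(2+\Lambda/2)$ bits per sender. Suppose that $e$ of the $N$ output letters of $\phi_L$ are corrupted, and apply the decoding rule of Lemma 3.

Call a slot $(l,i)$ with switch $\pm u_rv_{r'}$ *spoiled* if the output is corrupted at time $i$, or at the time when $u_r$ is sent, or at the time when $v_{r'}$ is sent. For fixed $l$, each of these three times is a bijective function of $i$. So at most $3\Lambda e$ slots are spoiled. A pair of unspoiled slots is decoded correctly. Including the header, each sender therefore has at most
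$$(2+3\Lambda)e\le 6ke/N$$
incorrect bits.

Except on an event whose probability tends to zero uniformly in the messages, $W_\eta$ corrupts at most $2\eta n$ of its outputs. Then $e\le2\eta N$, and at most $12\eta k$ bits per sender are incorrect.

By the Gilbert–Varshamov bound, there is a binary code of length $k$ with minimum distance greater than $24\eta k$ and at least $2^{k(1-h(24\eta))}$ words. If both senders use it as an outer code, the maximal error tends to zero. Other blocklengths are handled by padding. This gives the claimed sum rate.

## IV. The Converses

The converse has two main steps. A counting argument shows that a nearly optimal code keeps $\beta$ almost constant. A rigidity argument then extracts an approximate solution of the system.

**Definition 5.** Sets $A_1,A_2$ of control words of length $n$ are *$\varepsilon$-balanced* if

- $|\pi(A_\nu)|\ge2^{(2-\varepsilon)n}$ for $\nu=1,2$, and
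- the values of $\beta$ on $A_1\times A_2$ lie in an interval of length $\varepsilon n$.

### A. From Codes to Balanced Sets

**Lemma 4.** *Let $0<\varepsilon\le1$ and $L\ge4|\mathcal G|/\varepsilon$. If $\phi_L$ has a uniquely decodable pair with sum rate at least $4+\Lambda-\varepsilon/2$, then $\varepsilon$-balanced sets exist.*

*Proof.* By passing to a Cartesian power we may assume $n\ge4/\varepsilon$. Then
$$\log|\mathcal A_1||\mathcal A_2|-2\ge n(4+\Lambda-\varepsilon).\tag{5}$$
Let $A_\nu$ consist of the control words which occur in at least $|\mathcal A_\nu|2^{-|\mathcal G|n-1}$ codewords of $\mathcal A_\nu$. There are only $2^{|\mathcal G|n}$ control words, so at least half of the codewords have their control word in $A_\nu$. Counting the outputs produced by these codewords gives
$$|\pi(A_1)|\,|\pi(A_2)|\,2^{\Lambda n}\ge\tfrac14|\mathcal A_1||\mathcal A_2|.$$
Together with (5) and $|\pi(A_\nu)|\le2^{2n}$, this yields the first condition of Definition 5.

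Now take $(\mathbf x,\mathbf y)$ and $(\mathbf x',\mathbf y')$ in $A_1\times A_2$. Fix a codeword of sender 2 with control word $\mathbf y$. Combined with it, the codewords of sender 1 with control word $\mathbf x$ give distinct outputs. These outputs can differ only in the slots switched to sender 1. By (4),
$$\log|\mathcal A_1|-|\mathcal G|n-1\le\tfrac12\bigl(\Lambda n+L\beta(\mathbf x,\mathbf y)\bigr).$$
In the same way,
$$\log|\mathcal A_2|-|\mathcal G|n-1\le\tfrac12\bigl(\Lambda n-L\beta(\mathbf x',\mathbf y')\bigr).$$
Adding these and using (5), we obtain
$$\beta(\mathbf x',\mathbf y')-\beta(\mathbf x,\mathbf y)\le4|\mathcal G|n/L\le\varepsilon n.\qquad\text{∎}$$

The maximal error criterion is what makes the last inequality hold for *every* pair of control words. This will allow us to test the code with dependent messages.

### B. From Balanced Sets to Solutions

**Lemma 5.** *From the system one can compute an integer $c$ with the following property. If $0<\varepsilon\le1$ and there are $\varepsilon$-balanced sets of length $n$, then the system has a $c\,\varepsilon^{1/4}$-solution of dimension $n$.*

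*Proof.* Put $\theta=\sqrt\varepsilon$. All constants hidden in $O(\cdot)$ are computable from $K$, $m$ and the absolute constant $c_0$ of Lemma 7. They do not depend on $n$, $\varepsilon$ or $L$. By a *coupling* we mean a pair $(U,V)$ of random vectors, each uniform on $\{\pm1\}^\Omega$, with arbitrary dependence.

*1) Parametrization by headers.* For $\mathbf u\in\{\pm1\}^\Omega$, let $F(\mathbf u)\in A_1$ and $F'(\mathbf u)\in A_2$ be control words whose headers are nearest to $\mathbf u$. Lemma 6 in the Appendix gives
$$\mathbb E\,d_H(\pi F(U),U)\le\theta n,\qquad\mathbb E\,d_H(\pi F'(U),U)\le\theta n.\tag{6}$$
Let $\beta_0$ be the value of $\mathbb E\,\beta(F(U),F'(V))$ for independent $U,V$. Since the sets are balanced, every coupling satisfies
$$\bigl|\mathbb E\,\beta(F(U),F'(V))-\beta_0\bigr|\le\varepsilon n.\tag{7}$$
The entries $F_{\alpha,i}$ and $F'_{\alpha,i}$, for $\alpha\in\mathcal G$ and $i\in[1,n]$, are $\pm1$-valued functions on $\{\pm1\}^\Omega$.

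*2) Weakly dependent headers.* For a function $f$ on the cube, let $f^{=k}$ be the degree-$k$ part of its Fourier expansion. Write $f^\circ=f^{=1}$ and $[f,f']=\langle f^\circ,f'^\circ\rangle$. Take the coupling in which the pairs $(U_r,V_r)$ are independent with $\mathbb E\,U_rV_r=\theta$. Then
$$\mathbb E\,f(U)f'(V)=\sum_{k\ge0}\theta^k\langle f^{=k},f'^{=k}\rangle .$$
For $\pm1$-valued functions, $\sum_k|\langle f^{=k},f'^{=k}\rangle|\le1$ by Cauchy–Schwarz. Hence $\mathbb E\,\beta(F(U),F'(V))$ differs from $\beta_0+\theta\beta_1$ by at most $\theta^2Kn$, where
$$\begin{aligned}\beta_1={}&\sum_{i}\sum_{(\mu,g)\in\mathcal G^+}w_{\mu g}\bigl([F_{\mu g,i},F'_{\mu g,i}]-[F_{\mu0,i},F'_{\mu0,i}]\bigr)\\&+\sum_i\sum_{g,g'}s_{gg'}\bigl([F_{1g,i},F'_{2g',i}]-[F_{2g',i},F'_{1g,i}]\bigr).\end{aligned}\tag{8}$$
By (7),
$$|\beta_1|\le(K+1)\theta n.\tag{9}$$

*3) The two encoders are nearly equal and nearly linear.* For $\pm1$-valued $f,f'$, call $e=1-[f,f']$ the *defect* of the pair. Orthogonality gives
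$$2e=\|f-f^\circ\|_2^2+\|f'-f'^\circ\|_2^2+\|f^\circ-f'^\circ\|_2^2.\tag{10}$$
In particular $e\ge0$. Splitting $f-f'$ into its linear part and the rest shows that $\|f-f'\|_2^2\le4e$, that is,
$$\mathbb P[f\ne f']\le e.\tag{11}$$

If $(\tilde f,\tilde f')$ is a second pair, with defect $\tilde e$, then
$$\bigl|[f,\tilde f']-[\tilde f,f']\bigr|\le3(e+\tilde e).\tag{12}$$
Indeed, (11) gives $|\langle f,\tilde f'\rangle-\langle\tilde f,f'\rangle|\le2e+2\tilde e$. Replacing the two inner products by the brackets changes their difference by at most
$$\|f-f^\circ\|_2\|\tilde f'-\tilde f'^\circ\|_2+\|\tilde f-\tilde f^\circ\|_2\|f'-f'^\circ\|_2\le e+\tilde e,$$
where we used (10).

Let $e_\alpha$ be the sum over $i$ of the defects of $(F_{\alpha,i},F'_{\alpha,i})$. For any coordinate function $u_r$ one has $\|f-u_r\|_2^2=\|f-f^\circ\|_2^2+\|f^\circ-u_r\|_2^2$. So (10) implies
$$e\le\|f-u_r\|_2^2+\|f'-u_r\|_2^2=4\,\mathbb P[f\ne u_r]+4\,\mathbb P[f'\ne u_r].$$
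Applying this to the header entries and using (6), we get $e_{10}+e_{20}\le8\theta n$.

From (8) and (12),
$$\beta_1\le\sum_{(\mu,g)\in\mathcal G^+}w_{\mu g}(e_{\mu0}-e_{\mu g})+3\sigma\sum_{\alpha\in\mathcal G}e_\alpha .$$
Since $w_\alpha\ge3\sigma+1$, every $e_\alpha$ with $\alpha\in\mathcal G^+$ has coefficient at most $-1$ on the right. With (9) and the bound on $e_{10}+e_{20}$, it follows that
$$\sum_{\alpha\in\mathcal G}e_\alpha=O(\theta n).\tag{13}$$

*4) Passing to integer matrices.* By (10) and Lemma 7, if $(f,f')$ has defect $e$, then $f$ differs from some signed coordinate function with probability at most $2c_0e$. By (11), $f'$ differs from the same function with probability at most $(2c_0+1)e$. We apply this for $\alpha\in\mathcal G^+$ and use (6) for the headers.

With (13), we obtain matrices $T_\alpha$, $\alpha\in\mathcal G$, with rows indexed by $[1,n]$ and columns by $\Omega$. Each row has exactly one nonzero entry, which is $\pm1$. Moreover $T_{\mu0}\mathbf u=\mathbf u_\mu$, and
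$$\sum_{\alpha\in\mathcal G}\mathbb E\bigl[d_H(F_\alpha(U),T_\alpha U)+d_H(F'_\alpha(U),T_\alpha U)\bigr]=O(\theta n).\tag{14}$$
Inserting $\mathbf x_\alpha=T_\alpha\mathbf u$ and $\mathbf y_\alpha=T_\alpha\mathbf v$ into $\beta$ gives $\mathbf u^TB\mathbf v$, with the integer matrix
$$B=\sum_{(\mu,g)\in\mathcal G^+}w_{\mu g}\bigl(T_{\mu g}^TT_{\mu g}-T_{\mu0}^TT_{\mu0}\bigr)+\sum_{g,g'}s_{gg'}\bigl(T_{1g}^TT_{2g'}-T_{2g'}^TT_{1g}\bigr).\tag{15}$$
Changing one bit of a control word changes $\beta$ by at most $2K$. So (7) and (14) give $|\mathbb E\,U^TBV-\beta_0|=O(\theta n)$ for every coupling. For the independent coupling, $\mathbb E\,U^TBV=0$. Therefore
$$|\mathbb E\,U^TBV|=O(\theta n)\qquad\text{for every coupling.}\tag{16}$$

*5) The matrix $B$ vanishes outside a few rows and columns.* Let $\mathcal N$ be a maximal set of positions $(r,r')$ with $B_{rr'}\ne0$, no two of which share a row or a column. For $(r,r')\in\mathcal N$ set $V_{r'}=\operatorname{sgn}(B_{rr'})U_r$. Choose the remaining entries of $V$ uniformly and independently of everything else. This is a coupling, and
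$$\mathbb E\,U^TBV=\sum_{(r,r')\in\mathcal N}|B_{rr'}|\ge|\mathcal N|.$$
Let $E\subset\Omega$ be the set of all indices occurring in $\mathcal N$. By (16) and the maximality of $\mathcal N$,
$$|E|=O(\theta n),\qquad B_{rr'}=0\quad\text{for all }r,r'\notin E.\tag{17}$$

*6) Reading off the solution.* Let $I_\mu=\{i:(\mu,i)\notin E\}$. Let $N_\alpha(r)$ be the number of nonzero entries in column $r$ of $T_\alpha$. The first sum in (15) is diagonal and the second is antisymmetric. For $r=(\mu,i)$ with $i\in I_\mu$, the equation $B_{rr}=0$ therefore reads
$$\sum_{\alpha\in\mathcal G^+}w_\alpha N_\alpha(r)=\sum_{g=1}^Gw_{\mu g}.$$
By Lemma 2, column $r$ of $T_{\mu g}$ is a signed unit vector and column $r$ of $T_{3-\mu,g}$ is zero, for all $g\ge1$. For $g=0$ this holds by definition.

The columns $(\mu,i)$, $i\in I_\mu$, of $T_{\mu g}$ have disjoint supports, because each row has only one nonzero entry. Hence they are the columns $i\in I_\mu$ of some $n\times n$ signed permutation matrix $S_{\mu g}$. We take $S_{\mu0}=I$ and define $D_j$ by (1).

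For $i\in I_1$ and $i'\in I_2$, column $(1,i)$ of each $T_{2g'}$ is zero. So (15) and (17) give
$$0=B_{(1,i),(2,i')}=\sum_{g,g'}s_{gg'}(S_{1g}^TS_{2g'})_{ii'}=\sum_{j=1}^Jm^{j-1}(D_j)_{ii'}.$$
The $(D_j)_{ii'}$ are integers of absolute value less than $m$. Reducing modulo $m$ repeatedly shows that all of them vanish.

Thus all nonzero entries of $D_j$ lie in a total of $|E|$ rows and columns. The absolute values in any row or column of $D_j$ add up to less than $m$. Consequently
$$\|D_j\|^2\le m^2|E|/n=O(\sqrt\varepsilon).\qquad\text{∎}$$

### C. The Converse for Theorem 1

Given $\mathsf M$ and $\Delta$, compute the system and $\delta$ of Lemma 1, and the constant $c$ of Lemma 5. Choose a rational $\varepsilon\in(0,1]$ with $c\,\varepsilon^{1/4}\le\delta$. Set
$$L=\lceil4|\mathcal G|/\varepsilon\rceil,\qquad t=\lceil2\Delta/\varepsilon\rceil,\qquad\phi=\phi_L^t.$$
Then $\log|\mathcal Z|=t(4+\Lambda)$.

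Suppose that $\mathsf M$ does not halt. By Lemmas 1 and 5, there are no $\varepsilon$-balanced sets. By Lemma 4, every uniquely decodable pair for $\phi_L$ has sum rate below $4+\Lambda-\varepsilon/2$. A pair of blocklength $n$ for $\phi$ is a pair of blocklength $tn$ for $\phi_L$. Its sum rate is therefore below $\log|\mathcal Z|-t\varepsilon/2\le\log|\mathcal Z|-\Delta$. This completes the proof of Theorem 1. ∎

### D. The Converse for Theorem 2

Consider a code$(n,M_1,M_2,C_1,C_2)$ for $W_\eta$ with maximal error less than $1/2$. The output distribution depends on the codewords only through their image under $\phi^n$. So distinct message pairs must have distinct images.

If $(j,k)$ and $(j',k')$ produce the same transcript, then so does $(j,k')$, by induction on the rounds. The transcripts thus partition the message pairs into at most $2^{n(C_1+C_2)}$ product sets. On each of them, each codeword depends only on its sender's own message. The largest product set gives a uniquely decodable pair for $\phi$ with
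$$|\mathcal A_1||\mathcal A_2|\ge M_1M_2\,2^{-n(C_1+C_2)}.$$
Part 3 of Theorem 1 now yields the second bound of Theorem 2. ∎

## V. Applications and Numerical Example

### A. Applications to Coding Theorems

The capacity formulas of [1]–[4] optimize continuous information expressions over stochastic matrices whose sizes have computable bounds. For a given channel, any such formula can be evaluated to arbitrary accuracy by a grid search. By Corollary 1, no formula of this kind gives the maximal-error region. This remains true for any computable number of letters and auxiliary random variables.

There are also limits on code constructions and on converse methods separately.

**Corollary 2.** *Fix a positive integer $\Delta$.*

1. *There is no computable function $n(\phi)$ such that every deterministic MAC $\phi$ has a uniquely decodable pair of blocklength at most $n(\phi)$ and sum rate at least $C_{\max}(\phi)-\Delta$.*
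2. *Let $\mathcal U$ be a recursively enumerable set of true statements of the form "$C_{\max}(\phi)\le R$", with $R$ rational. Then there is a deterministic MAC with $C_{\max}(\phi)\le\log|\mathcal Z|-\Delta$ for which $\mathcal U$ contains no bound better than $\log|\mathcal Z|$.*

*Proof.* 1) Exhaustive search up to blocklength $n(\phi)$ would contradict Corollary 1.

2) Suppose there is no such MAC. Then $\mathsf M$ fails to halt exactly if $\mathcal U$ contains a bound below $\log|\mathcal Z|$ for the channel of Theorem 1. The non-halting machines would be recursively enumerable, which is false. ∎

Part 2 applies to every computable hierarchy of outer bounds, and to the bounds provable in any sound, effectively axiomatized theory.

### B. A Numerical Example

A reduced switch channel shows how matrix equations determine the blocklength of perfect codes. Let the control letters be $(x_0,x_1)\in\{\pm1\}^2$, with header $x_0$, and let
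$$\beta(x,y)=2x_1y_1-2x_0y_0+x_1y_0+x_0y_1,\qquad L=3.$$
There are 18 lanes, and the output has 20 bits.

At blocklength 2, let both senders use $\mathbf x_1=S\mathbf x_0$ with
$$S=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Since $S^TS=I$ and $S^T=-S$, the form $\beta$ vanishes on all pairs of control words. The pairing of Lemma 3 gives the optimal sum rate 20.

At blocklength 1 this rate is impossible. If it were attained, each pair of headers $(u,v)$ would occur in exactly $2^{18}$ pairs of codewords. Let $f(u)$ and $f'(v)$ be the most frequent values of $x_1$ and $y_1$ among the codewords with these headers. The count in Lemma 4 shows that $\beta((u,f(u)),(v,f'(v)))$ varies by at most $4/3$. Its values are even integers, so it is constant. But its coefficient of $uv$ is $2ab-2+a+b$, where $a,b\in\{0,\pm1\}$ are the linear coefficients of $f$ and $f'$. This number is never zero.

## VI. Conclusion and Outlook

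Under average error, the two-user MAC has a single-letter capacity region, and the benefit of conferencing can be calculated. Under maximal error, neither the sum capacity nor the required amount of conferencing can be approximated by an algorithm. The general problem left open by Dueck's example thus has no computable solution.

By [6] and [7], encoder randomization or a helper of arbitrarily small positive rate restores the average-error rates. For the channels of Theorem 1, the resulting gain is either zero or at least $\Delta$ bits, and no algorithm can tell which.

Our gap is an arbitrary additive constant, but it is small compared with $\log|\mathcal Z|$. It remains open whether approximation to within every fixed factor greater than 1 is possible, and whether some single channel has a noncomputable number as its sum capacity. The proof uses the product structure of a two-sender code in an essential way, so it does not decide the computability of Shannon's single-user zero-error capacity.

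## Appendix

We first record two facts about the discrete cube.

**Lemma 6.** *If $A\subset\{\pm1\}^{2n}$ has $|A|\ge2^{(2-\varepsilon)n}$ and $U$ is uniform, then $\mathbb E\,d_H(U,A)\le\sqrt\varepsilon\,n$.*

*Proof.* Let $a=\mathbb E\,d_H(U,A)$. Changing one coordinate of $U$ changes $d_H(U,A)$ by at most 1. McDiarmid's inequality [21] gives
$$2^{-\varepsilon n}\le\mathbb P[d_H(U,A)=0]\le\exp(-a^2/n).\qquad\text{∎}$$

**Lemma 7** (Friedgut, Kalai and Naor [20]; see [22, Section 2.5]). *There is an absolute integer constant $c_0$ with the following property. For every $N\ge1$ and every $f:\{\pm1\}^N\to\{\pm1\}$, there are a coordinate $r$ and a sign $s$ such that*
$$\mathbb P[f(U)\ne sU_r]\le c_0\|f-f^{=1}\|_2^2.$$

A *projective measurement* is a family of orthogonal projections on a finite-dimensional Hilbert space which add up to the identity. We write $\tau$ for the normalized trace.

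**Lemma 8** (Bowen, Chapman and Vidick [17, Theorem 1.1]). *From a Turing machine $\mathsf M$ one can compute a nonempty finite set $Q$, an integer $\ell\ge1$ and a set $\mathcal F\subset(Q\times\mathbb F_2^\ell)^2$ with the following properties.*

1. *If $\mathsf M$ halts, there are a dimension $d$ and, for each $q\in Q$, a homomorphism $\gamma\mapsto S_{q\gamma}$ from $\mathbb F_2^\ell$ to the $d\times d$ signed permutation matrices, such that the projections*
$$P_{qa}=2^{-\ell}\sum_\gamma(-1)^{a\cdot\gamma}S_{q\gamma}$$
*satisfy $P_{qa}P_{q'b}=0$ for all $(q,a,q',b)\in\mathcal F$.*
2. *If $\mathsf M$ does not halt, then all projective measurements $(P_{qa})_{a\in\mathbb F_2^\ell}$, $q\in Q$, on a common finite-dimensional space satisfy*
$$\sum_{(q,a,q',b)\in\mathcal F}\tau(P_{qa}P_{q'b})\ge\tfrac12 .$$

In the terminology of [17], $Q$ is the question set of a tailored game. The set $\mathcal F$ lists the rejected answer pairs for question pairs of positive probability. Part 1 is the existence of a perfect permutation strategy, acting on antisymmetric functions; we do not need its further properties. Part 2 follows from the bound $1/2$ on the synchronous value. Answers of different lengths are padded with bits which the game ignores and which are represented by the identity matrix in part 1.

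*Proof of Lemma 1.* The index set $[0,G]$ is identified with the pairs $(q,\gamma)\in Q\times\mathbb F_2^\ell$, where all pairs $(q,0)$ are merged into the index $0$. We write $S_{q\gamma}$ for $S_{1,(q,\gamma)}$ and $S'_{q\gamma}$ for $S_{2,(q,\gamma)}$. The system consists of the equations
$$S_{q\gamma}^TS'_{q\gamma'}-S_{q0}^TS'_{q,\gamma+\gamma'}=0\qquad(q\in Q,\ \gamma,\gamma'\in\mathbb F_2^\ell),\tag{18}$$
$$\sum_{\gamma,\gamma'}(-1)^{a\cdot\gamma+b\cdot\gamma'}S_{q\gamma}^TS'_{q'\gamma'}=0\qquad((q,a,q',b)\in\mathcal F).\tag{19}$$
Put $k=2^\ell$ and $\delta=1/(20k^3(|\mathcal F|+1))$.

If $\mathsf M$ halts, take $S=S'$ from Lemma 8. These matrices are orthogonal involutions and hence symmetric. So (18) and (19) hold exactly.

Conversely, suppose that there is a $\delta$-solution. We use repeatedly that multiplication by a matrix of operator norm at most 1 does not increase $\|\cdot\|$. The cases $\gamma'=\gamma$ and $\gamma'=0$ of (18) give $\|S_{q\gamma}-S'_{q\gamma}\|\le\delta$ and $\|S_{q\gamma}^T-S'_{q\gamma}\|\le\delta$. Hence
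$$\|S'^{\,T}_{q\gamma}-S'_{q\gamma}\|\le2\delta,\qquad\|S'_{q\gamma}S'_{q\gamma'}-S'_{q,\gamma+\gamma'}\|\le2\delta .$$
Set $V_{qa}=k^{-1}\sum_\gamma(-1)^{a\cdot\gamma}S'_{q\gamma}$. These matrices have operator norm at most 1 and satisfy $\sum_aV_{qa}=I$. Averaging the last two bounds gives
$$\|V_{qa}^T-V_{qa}\|\le2\delta,\qquad\|V_{qb}V_{qa}-1_{\{a=b\}}V_{qa}\|\le2\delta.\tag{20}$$
Similarly, (19) gives $\|V_{qa}V_{q'b}\|\le2\delta$ for $(q,a,q',b)\in\mathcal F$.

It remains to round the $V_{qa}$ to projective measurements. Fix $q$, drop it from the notation, and relabel the answers as $1,\dots,k$. By (20), the symmetric matrix $H=\frac12\sum_bb\,(V_b+V_b^T)$ satisfies
$$\|(H-aI)V_a\|\le3k^2\delta .$$
Assign each eigenvalue of $H$ to a nearest integer in $[1,k]$, and let $P_a$ be the spectral projection belonging to $a$. Then $(P_a)_a$ is a projective measurement. The eigenvalues not assigned to $a$ are at distance at least $1/2$ from $a$, so $\|(I-P_a)V_a\|\le6k^2\delta$. The identity
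$$P_a-V_a=\sum_{b\ne a}P_a(I-P_b)V_b-(I-P_a)V_a$$
now gives $\|P_a-V_a\|\le6k^3\delta$.

For every $(q,a,q',b)\in\mathcal F$ it follows that
$$\tau(P_{qa}P_{q'b})=\|P_{qa}P_{q'b}\|^2\le(14k^3\delta)^2 .$$
By the choice of $\delta$, the sum over $\mathcal F$ is less than $1/2$. By part 2 of Lemma 8, $\mathsf M$ halts. ∎
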